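\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,mathtools,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
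\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{innerass}{Assumption}
\newenvironment{namedass}[1]
  {\renewcommand\theinnerass{#1}\innerass}{\endinnerass}

\begin{document}

\title{The inverse Galois problem for $p$-adic Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which Lie algebras over $\Q_p$ come from Galois extensions of $\Q$.
For every prime $p$, we show that all Lie algebras of dimension at most four
do, and that this fails in dimension five. We solve the problem for nilpotent
Lie algebras with two generators and, under Leopoldt's conjecture, we reduce
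the general nilpotent case to a question about finite Galois groups. We also
realise the anisotropic Lie algebras attached to division algebras of even
degree. All the extensions that we construct are ramified at finitely many
primes.
\end{abstract}

\tableofcontents

\section{Introduction}

Galois extensions whose group is a $p$-adic Lie group are the basic objects of
non-commutative Iwasawa theory. Every $p$-adic Galois representation cuts out
such an extension, and its coarsest invariant is the Lie algebra of the Galois
group. We say that a finite-dimensional Lie algebra $\fg$ over $\Q_p$ is
\emph{Galois} if there is a Galois extension $L/\Q$ such that $\Gal(L/\Q)$ is a
$p$-adic Lie group with Lie algebra $\fg$. The inverse Galois problem in this
setting asks which Lie algebras are Galois.

It is well known that not every compact $p$-adic Lie group is a Galois group
over $\Q$, since the Kronecker-Weber theorem rules out $\Z_p^2$ (see
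\cite[\S2.1]{Serre}). That example says nothing about Lie algebras: the
$\Z_p^2$-extension of an imaginary quadratic field is Galois over $\Q$, so
$\Q_p^2$ is Galois. The difference comes from the finite groups of automorphisms
of $\fg$, and especially from the action of complex conjugation.

In this article, we give a sufficient condition and a necessary condition for
$\fg$ to be Galois, both in terms of these finite groups. They are close enough
to determine the first dimension in which the problem has a negative answer,
and to settle it for nilpotent Lie algebras with two generators.

\subsection{Main Results}

Throughout, $p$ is an arbitrary prime, and Lie algebras are finite-dimensional
over $\Q_p$. We write $\fg^\ab=\fg/[\fg,\fg]$. Whenever we show that a Lie
algebra is Galois, the extension is ramified at finitely many primes. Whenever
we show that it is not, no restriction on the ramification is imposed.

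\begin{theorem}(Theorems \ref{th:four} and \ref{th:five})
Every Lie algebra of dimension at most four is Galois. There is a solvable Lie
algebra of dimension five that is not Galois.
\label{th:intro:small}
\end{theorem}

\begin{theorem}(Theorem \ref{th:twogen})
Let $\fg$ be a nilpotent Lie algebra with $\dim\fg^\ab=2$. Then $\fg$ is Galois
if and only if it has an automorphism of finite even order that does not act on
$\fg^\ab$ as a scalar.
\label{th:intro:twogen}
\end{theorem}

Both theorems are unconditional. For more generators, we have the following.

\begin{theorem}(Theorem \ref{th:nilpotent})
Let $\fg$ be a nilpotent Lie algebra. Assume either that the finite subgroups
of $\Aut(\fg)$ are abelian, or that Leopoldt's conjecture holds at $p$ for all
number fields. Then $\fg$ is Galois if and only if there are a finite Galois
extension $K/\Q$, with group $\Delta$ and complex conjugation $c$, and an
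action of $\Delta$ on $\fg$ such that $\fg^\ab$ is a quotient of the
$\Delta$-module
\[\Q_p\oplus\Q_p[\Delta](1-c).\]
\label{th:intro:nilpotent}
\end{theorem}

Our method does not use nilpotent elements, so it also applies to anisotropic
Lie algebras. If $D$ is a central division algebra over a finite extension of
$\Q_p$, we denote by $\fsl_1(D)$ its elements of reduced trace zero.

\begin{theorem}(Theorem \ref{th:reductive})
If $D$ has even degree, then $\fsl_1(D)$ is Galois. If $D$ has any degree and
$k\geq2$, then $\fsl_1(D)^k$ is Galois. More generally, a reductive Lie algebra
is Galois provided that no simple factor $\fsl_1(D)$, with $D$ of odd degree,
occurs in it with multiplicity exactly one.
\label{th:intro:reductive}
\end{theorem}

These results fall short of a classification of all Galois Lie algebras. In
particular, we do not know whether $\fsl_1(D)$ is Galois when $D$ is central
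over $\Q_p$ and has odd degree greater than one (see Remark \ref{rem:odd}).
Moreover, the nilpotent case already involves the inverse Galois problem for
finite groups (see Remark \ref{rem:igp}).

\subsection{Relation with the existing literature}

Earlier work has concentrated on representations with large image in split
reductive groups. Greenberg \cite{Greenberg} obtained open subgroups of
$\GL_n(\Z_p)$ as Galois groups over $\Q$ from $p$-rational fields, whose maximal
pro-$p$ extension unramified outside $p$ has a free Galois group. Cornut and Ray
\cite{CornutRay} extended this construction to other reductive groups.
Deformation theory was applied to the same question in \cite{Tang}, \cite{Ray21}
and \cite{Ray26}, and geometric families in \cite{Katz}.

The closest work is that of Maire \cite{Maire}, who realised open subgroups of
$\GL_n(\Z_p)$ for all $n$ and all odd $p$. The idea of matching generators of
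the target, on which a finite group acts, with the generators supplied by class
field theory is taken from \cite{Greenberg} and \cite{Maire}. Here we work with
rational instead of integral cohomology. As a result, we need neither
$p$-rationality nor any condition on the order of the finite group, and the Lie
algebra may be arbitrary.

The deformation argument in \S\ref{sec:deformation} is a $p$-adic version of the
classical principle that a homomorphism is unobstructed when $H^2$ vanishes
\cite{NijenhuisRichardson}. Lemma \ref{lem:generation} is an equivariant form of
Kuranishi's theorem \cite{Kuranishi} that a semisimple Lie algebra has two
generators. The main arithmetic input is Brumer's theorem \cite{Brumer}.

\subsection{Structure}

In \S\ref{sec:deformation}, we deform linear cocycles into non-abelian ones.
This is applied to Galois groups in \S\ref{sec:galois}, which contains the
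sufficient condition (Theorem \ref{th:criterion}) and the necessary one
(Proposition \ref{prop:obstruction}). The facts about automorphisms of Lie
algebras that we need are collected in \S\ref{sec:algebra}. Nilpotent Lie
algebras are treated in \S\ref{sec:nilpotent}, and the remaining main results
are proved in \S\ref{sec:applications}.

\section{Deformation of cocycles}
\label{sec:deformation}

\subsection{The Campbell-Hausdorff group}

Let $\fg$ be a Lie algebra and let $\GG$ be a profinite group that acts
continuously on $\fg$, by Lie automorphisms, through a finite quotient.

\begin{notation}
Fix a $\GG$-stable lattice $\fl\subset\fg$, and let $\|\cdot\|$ be the norm on
$\fg$ with unit ball $\fl$ and values in $p^{\Z}\cup\{0\}$. It is
$\GG$-invariant. Let $B_\varepsilon=\{a\in\fg:\|a\|\leq\varepsilon\}$.
\end{notation}

There is $\varepsilon_0>0$ such that, for $0<\varepsilon\leq\varepsilon_0$, the
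Campbell-Hausdorff series
\[a*b=a+b+r(a,b),\qquad r(a,b)=\tfrac12[a,b]+\cdots,\]
converges on $B_\varepsilon\times B_\varepsilon$ and makes $B_\varepsilon$ a
compact $p$-adic Lie group with Lie algebra $\fg$ (see \cite[Ch.~II, \S8 and
Ch.~III, \S4]{Bourbaki}). The group $\GG$ acts on it by automorphisms, and the
$n$-th power of $a$ is $na$.

The convergent power series $r$ has no terms of degree less than two. Hence
there is a constant $C\geq1$ such that
\begin{equation}
\|r(a,b)-r(a',b')\|\leq C\varepsilon\max\bigl(\|a-a'\|,\|b-b'\|\bigr)
\label{eq:lipschitz}
\end{equation}
whenever $\varepsilon\leq\varepsilon_0$ and $a,b,a',b'\in B_\varepsilon$. In
particular, $\|r(a,b)\|\leq C\varepsilon^2$.

\begin{lemma}
A closed subgroup $H$ of $(B_\varepsilon,*)$ that contains a set of generators
of the Lie algebra $\fg$ is open.
\label{lem:open}
\end{lemma}

\begin{proof}
A closed subgroup is a Lie subgroup. If $a\in H$, then $\Z_pa\subset H$, so $a$
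lies in the Lie algebra of $H$. This Lie algebra is therefore $\fg$.
\end{proof}

\begin{remark}
The tuples that generate $\fg$ form a Zariski open subset of $\fg^m$. Indeed, a
tuple generates if and only if some family of $\dim\fg$ iterated brackets of
its entries has non-zero determinant.
\label{rem:zariski}
\end{remark}

\subsection{Approximate cocycles}

Let $C^i$ be the Banach space of continuous maps $\GG^i\to\fg$, with the
supremum norm, and let $d$ be the differential of inhomogeneous cochains. It
does not increase norms. All cohomology groups are continuous cohomology
groups.

\begin{namedass}{(Coh)}
The group $H^2(\GG,\fl)$ is finite, and $H^3(\GG,\fl)$ is a finitely generated
$\Z_p$-module.
\label{ass:coh}
\end{namedass}

\begin{lemma}
Under Assumption \ref{ass:coh}, there is a constant $C_1\geq1$ with the
following property. For every $\varphi\in C^2$, there is $u\in C^1$ such that
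\[\|u\|\leq C_1\|\varphi\|,\qquad \|\varphi-du\|\leq C_1\|d\varphi\|.\]
\label{lem:linear}
\end{lemma}

\begin{proof}
Let $p^e$ annihilate $H^2(\GG,\fl)$ and the torsion subgroup of $H^3(\GG,\fl)$.
If $d\varphi\neq0$, multiply it by a power of $p$ so that it has norm one. The
result is a cocycle with values in $\fl$ whose class is torsion, so its
multiple by $p^e$ is the coboundary of a cochain with values in $\fl$. Hence
there is $\psi\in C^2$ with
\[d\psi=d\varphi,\qquad\|\psi\|\leq p^e\|d\varphi\|.\]
If $d\varphi=0$, take $\psi=0$. Now $\varphi-\psi$ is a cocycle of norm at most
$p^e\|\varphi\|$. The same argument in degree two gives $\varphi-\psi=du$ with
$\|u\|\leq p^{2e}\|\varphi\|$. We can thus take $C_1=p^{2e}$.
\end{proof}

\begin{definition}
The \emph{defect} of a cochain $f\in C^1$ with $\|f\|\leq\varepsilon_0$ is the
element $\Phi_f\in C^2$ given by
\[\Phi_f(g,h)=f(g)*gf(h)-f(gh)=df(g,h)+r\bigl(f(g),gf(h)\bigr).\]
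\end{definition}

\begin{lemma}
If $\|f\|\leq\varepsilon\leq\varepsilon_0$, then
$\|d\Phi_f\|\leq C\varepsilon\|\Phi_f\|$.
\label{lem:bianchi}
\end{lemma}

\begin{proof}
Write $\Phi=\Phi_f$, and let $\equiv$ denote equality up to an element of norm
at most $C\varepsilon\|\Phi\|$. By \eqref{eq:lipschitz}, for $g,h,k\in\GG$,
\begin{align*}
\bigl(f(g)*gf(h)\bigr)*ghf(k)&=\bigl(f(gh)+\Phi(g,h)\bigr)*ghf(k)\\
&\equiv f(ghk)+\Phi(gh,k)+\Phi(g,h),\\
f(g)*g\bigl(f(h)*hf(k)\bigr)&=f(g)*\bigl(gf(hk)+g\Phi(h,k)\bigr)\\
&\equiv f(ghk)+\Phi(g,hk)+g\Phi(h,k).
\end{align*}
The left-hand sides are equal by associativity. Subtracting, we obtain that
$d\Phi(g,h,k)\equiv0$.
\end{proof}

\begin{proposition}
Suppose that Assumption \ref{ass:coh} holds. Let $f_0\in C^1$ be a cocycle whose
norm $\varepsilon$ satisfies $0<\varepsilon\leq\varepsilon_0$ and
$CC_1\varepsilon<1$. Then there is a continuous map $f:\GG\to B_\varepsilon$
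such that
\[f(gh)=f(g)*gf(h)\quad\forall g,h\in\GG,\qquad
\|f-f_0\|\leq CC_1\varepsilon^2.\]
\label{prop:deformation}
\end{proposition}

\begin{proof}
Put $\eta=CC_1\varepsilon$. We construct inductively cochains $f_n$ with
\[\|f_n\|\leq\varepsilon,\qquad\|\Phi_{f_n}\|\leq C\varepsilon^2\eta^n.\]
These bounds hold for $n=0$ because $df_0=0$. Given $f_n$, let $u_n$ be the
cochain attached to $\Phi_{f_n}$ by Lemma \ref{lem:linear}, and set
$f_{n+1}=f_n-u_n$. Then $\|u_n\|\leq\varepsilon\eta^{n+1}$, so
$\|f_{n+1}\|\leq\varepsilon$.

By Lemmas \ref{lem:linear} and \ref{lem:bianchi}, and by \eqref{eq:lipschitz},
respectively, we have
\begin{align*}
\|\Phi_{f_n}-du_n\|&\leq C_1\|d\Phi_{f_n}\|\leq\eta\|\Phi_{f_n}\|,\\
\|\Phi_{f_{n+1}}-(\Phi_{f_n}-du_n)\|&\leq C\varepsilon\|u_n\|
\leq\eta\|\Phi_{f_n}\|.
\end{align*}
The ultrametric inequality completes the induction. The sequence $(f_n)$
converges uniformly to a cochain $f$ with $\Phi_f=0$ and
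$\|f-f_0\|\leq\varepsilon\eta$.
\end{proof}

\section{Galois Lie algebras}
\label{sec:galois}

\subsection{Class field theory}

\begin{notation}
Let $K/\Q$ be a finite Galois extension with group $\Delta$, and let
$c\in\Delta$ be a complex conjugation, possibly trivial. Let $K_S$ be the
maximal extension of $K$ unramified outside the places above $p$ and $\infty$.
It is Galois over $\Q$, and we put
\[\GG=\Gal(K_S/\Q),\qquad P=\Gal(K_S/K).\]
Let $\widetilde K$ be the compositum of the $\Z_p$-extensions of $K$, and
consider the $\Q_p[\Delta]$-module
$A_K=\Gal(\widetilde K/K)\otimes_{\Z_p}\Q_p$.
\label{not:K}
\end{notation}

We recall some standard facts (see \cite[Ch.~X, \S3]{NSW}). The field
$\widetilde K$ is contained in $K_S$. Class field theory and the $p$-adic
logarithm give an exact sequence of $\Delta$-modules
\begin{equation}
\mathcal O_K^\times\otimes\Q_p\xrightarrow{\ \log\ }K\otimes\Q_p
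\longrightarrow A_K\longrightarrow0.
\label{eq:cft}
\end{equation}
By the normal basis theorem, $A_K$ is thus a quotient of $\Q_p[\Delta]$.

\begin{namedass}{(Leo)}
The field $K$ satisfies Leopoldt's conjecture at $p$, that is, the first map in
\eqref{eq:cft} is injective.
\label{ass:leo}
\end{namedass}

\begin{theorem}(Brumer \cite{Brumer})
Assumption \ref{ass:leo} holds for every $p$ if $K$ is an abelian extension of
$\Q$ or of an imaginary quadratic field.
\label{th:brumer}
\end{theorem}

\begin{lemma}
Under Assumption \ref{ass:leo}, we have
\[A_K\cong\Q_p\oplus\Q_p[\Delta](1-c).\]
Moreover, Assumption \ref{ass:coh} holds for every action of $\Delta$ on a Lie
algebra $\fg$, and restriction to $P$ gives
$H^1(\GG,\fg)\cong\Hom_\Delta(A_K,\fg)$.
\label{lem:cohomology}
\end{lemma}

\begin{proof}
By Dirichlet's unit theorem,
$(\mathcal O_K^\times\otimes\Q_p)\oplus\Q_p\cong\Q_p[\Delta](1+c)$. The first
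claim follows from \eqref{eq:cft} and the semisimplicity of $\Q_p[\Delta]$.

In particular, $\dim H^1(P,\Q_p)=1+r_2$, where $r_2$ is the number of complex
places of $K$. Tate's Euler characteristic formula \cite[Theorem 8.7.4]{NSW}
gives
\[1-\dim H^1(P,\Q_p)+\dim H^2(P,\Q_p)=-r_2,\]
so $H^2(P,\Q_p)=0$. Since $\Delta$ is finite and $\fg$ is a $\Q$-vector space,
restriction identifies $H^i(\GG,\fg)$ with $H^i(P,\fg)^\Delta$. This proves the
last claim and shows that $H^2(\GG,\fg)=0$.

The cohomology groups of $P$ with coefficients in finite $p$-primary modules
are finite \cite[Theorem 8.3.20]{NSW}. By the Hochschild-Serre spectral
sequence, the same holds for $\GG$. Hence the $\Z_p$-modules $H^i(\GG,\fl)$ are
finitely generated, and $H^i(\GG,\fl)\otimes\Q_p=H^i(\GG,\fg)$ (see
\cite[Ch.~II, \S7]{NSW}). Assumption \ref{ass:coh} follows.
\end{proof}

\subsection{A sufficient condition}

Let $\Delta$ be a finite group acting on $\fg$, not necessarily faithfully, and
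let $c\in\Delta$ satisfy $c^2=1$.

\begin{namedass}{(Gen)}
There are $x\in\fg^\Delta$ and $y\in\fg$, with $cy=-y$, such that $x$ and the
orbit $\Delta y$ generate the Lie algebra $\fg$.
\label{ass:gen}
\end{namedass}

Equivalently, $\fg$ is generated by the image of a $\Delta$-equivariant linear
map from $\Q_p\oplus\Q_p[\Delta](1-c)$. The elements $x$ and $y$ are the images
of $1\in\Q_p$ and of $(1-c)/2$.

\begin{theorem}
Let $K$, $\Delta$ and $c$ be as in Notation \ref{not:K}, and let $\Delta$ act
on $\fg$. Under Assumptions \ref{ass:leo} and \ref{ass:gen}, there is a Galois
extension $L/\Q$, with $K\subset L\subset K_S$, whose Galois group is a $p$-adic
Lie group with Lie algebra $\fg$.
\label{th:criterion}
\end{theorem}

\begin{proof}
We may assume that $\fg\neq0$. By Lemma \ref{lem:cohomology} and Assumption
\ref{ass:gen}, there are a cocycle $z:\GG\to\fg$ and elements
$g_1,\ldots,g_m\in P$ such that $z(g_1),\ldots,z(g_m)$ generate $\fg$.

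For $N$ large, apply Proposition \ref{prop:deformation} to $f_0=p^Nz$, with
$\varepsilon=p^{-N}\|z\|$. The resulting map $f$ satisfies
\[\|p^{-N}f-z\|\leq CC_1p^{-N}\|z\|^2.\]
By Remark \ref{rem:zariski}, the elements $f(g_1),\ldots,f(g_m)$ generate $\fg$
once $N$ is large enough. The map
\[\rho:\ \GG\to B_\varepsilon\rtimes\Delta,\qquad g\mapsto(f(g),g|_K),\]
is a continuous homomorphism. By Lemma \ref{lem:open}, $\rho(P)$ is open in
$B_\varepsilon$. We take $L$ to be the fixed field of the kernel of $\rho$.
\end{proof}

\begin{corollary}
If Assumption \ref{ass:gen} holds for a finite abelian group $\Delta$, then
$\fg$ is Galois.
\label{cor:abelian}
\end{corollary}

\begin{proof}
By Theorems \ref{th:brumer} and \ref{th:criterion}, it is enough to realise the
pair $(\Delta,c)$ by a number field. Write $\Delta=\prod_i\Z/m_i\Z$ and
$c=(c_i)$. Choose distinct primes $\ell_i$ such that
\[\ell_i\equiv1\ (\mathrm{mod}\ 2m_i)\ \text{ if }c_i=0,\qquad
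\ell_i\equiv1+m_i\ (\mathrm{mod}\ 2m_i)\ \text{ if }c_i\neq0.\]
They exist by Dirichlet's theorem, since $m_i$ is even in the second case. The
subfield of degree $m_i$ of $\Q(\mu_{\ell_i})$ is real exactly when $c_i=0$, so
the compositum of these subfields has the required property.
\end{proof}

\subsection{A necessary condition}

\begin{proposition}
Suppose that $\fg$ is Galois. Then there is a finite subgroup $\Delta$ of the
image of $\Aut(\fg)$ in $\GL(\fg^\ab)$, and a Galois extension $K/\Q$ with
group $\Delta$, such that $\fg^\ab$ is a quotient of the $\Delta$-module $A_K$.
\label{prop:obstruction}
\end{proposition}

\begin{proof}
Let $G=\Gal(L/\Q)$ have Lie algebra $\fg$. Choose an open normal subgroup $U$ of
$G$ on which the logarithm is defined and satisfies the Campbell-Hausdorff
formula, and which acts trivially on $\fg^\ab$ under the adjoint action. The
logarithm induces a $G$-equivariant continuous homomorphism
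\[\lambda:\ U\to\fg^\ab,\]
whose image spans $\fg^\ab$.

Let $G_0\supset U$ be the kernel of the action of $G$ on $\fg^\ab$, let $K$ be
its fixed field and let $\Delta=G/G_0$. Since $U$ has finite index, restriction
is an isomorphism
\[H^1(G_0,\fg^\ab)^G\cong H^1(U,\fg^\ab)^G.\]
Hence $\lambda$ extends to a $G$-equivariant continuous homomorphism
$G_0\to\fg^\ab$. Its image is a lattice, so it cuts out a subfield of
$\widetilde K$. This gives the required surjection from $A_K$.
\end{proof}

\begin{corollary}
If $\fg$ is Galois, the subspace of $\fg^\ab$ fixed by $\Aut(\fg)$ has dimension
at most one.
\label{cor:fixed}
\end{corollary}

\begin{proof}
By Proposition \ref{prop:obstruction} and \eqref{eq:cft}, $\fg^\ab$ is a
quotient of $\Q_p[\Delta]$, which contains the trivial representation once.
\end{proof}

\section{Automorphisms of Lie algebras}
\label{sec:algebra}

\subsection{The nilpotent case}

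\begin{lemma}
Let $\fg$ be nilpotent. The kernel of $\Aut(\fg)\to\GL(\fg^\ab)$ is
torsion-free, and every finite subgroup of the image lifts isomorphically to
$\Aut(\fg)$.
\label{lem:lift}
\end{lemma}

\begin{proof}
Let $\fg=\fg_1\supset\fg_2\supset\cdots$ be the lower central series. For
$i\geq1$, let $\fd_i$ be the Lie algebra of derivations sending $\fg$ into
$\fg_{i+1}$. Then $N_i=\exp(\fd_i)$ is the group of automorphisms that are
trivial on $\fg/\fg_{i+1}$. The $N_i$ form a finite filtration of the kernel
$N_1$ by normal subgroups of $\Aut(\fg)$, and the quotients
$N_i/N_{i+1}\cong\fd_i/\fd_{i+1}$ are $\Q$-vector spaces. This proves the first
claim. A finite group has trivial $H^2$ with coefficients in a $\Q$-vector
space, so it can be lifted successively from $\Aut(\fg)/N_i$ to
$\Aut(\fg)/N_{i+1}$.
\end{proof}

\begin{lemma}
If $\fg$ is nilpotent, Assumption \ref{ass:gen} holds if and only if $\fg^\ab$
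is a quotient of $\Q_p\oplus\Q_p[\Delta](1-c)$.
\label{lem:frattini}
\end{lemma}

\begin{proof}
An equivariant linear map to $\fg^\ab$ lifts to $\fg$, because $\Q_p[\Delta]$ is
semisimple. A subspace generates $\fg$ if and only if it surjects onto
$\fg^\ab$.
\end{proof}

\subsection{The semisimple case}

\begin{lemma}
Let $\theta$ be an involution of a semisimple Lie algebra $\fs$ that does not
fix any non-zero ideal pointwise. Then $\fs$ is generated by two elements $x$
and $y$ with $\theta x=x$ and $\theta y=-y$.
\label{lem:generation}
\end{lemma}

\begin{proof}
Let $\fk$ and $\fp$ be the eigenspaces of $\theta$ for $1$ and $-1$. The
subspace $\fp+[\fp,\fp]$ is a $\theta$-stable ideal, and $\theta$ is trivial on
the complementary ideal. Hence $\fp$ generates $\fs$. By Remark
\ref{rem:zariski} and the Zariski density of the rational points of
$\fk\times\fp$, it is enough to find $x$ and $y$ after extending scalars to
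$\overline\Q_p$.

Let $\ft$ be a Cartan subalgebra of the reductive Lie algebra $\fk$. Its
centraliser $\fh$ in $\fs$ is a Cartan subalgebra of $\fs$ (see \cite[Ch.~X,
\S5]{Helgason}). Thus $\fh=\ft\oplus\fa$, with $\fa=\fh\cap\fp$, and no root of
$\fh$ vanishes on $\ft$. Let $R$ be the set of roots $\beta$ whose root space
$\fs_\beta$ is not contained in $\fk$. It is stable under $\theta$, it contains
every root that is non-zero on $\fa$, and
\[\fp\subset\fa\oplus\bigoplus_{\beta\in R}\fs_\beta.\]
For $\beta\in R$ and $0\neq e\in\fs_\beta$, the element $e-\theta e\in\fp$ has a
non-zero component in $\fs_\beta$.

Choose $x\in\ft$ and $a\in\fa$ such that all the $\beta(x)$ are non-zero and the
$\beta(x+a)$ are non-zero and pairwise distinct. Choose $y\in\fp$ with component
$a$ in $\fh$ and with a non-zero component in $\fs_\beta$ for every
$\beta\in R$. Let $\fm$ be the subalgebra generated by $x$ and $y$. It is
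$\theta$-stable.

The projection of $\fs$ onto $\fh=\ker(\ad x)$ is a polynomial in $\ad x$, so
$a\in\fm$. The projection onto each root space is a polynomial in $\ad(x+a)$, so
$\fs_\beta\subset\fm$ for all $\beta\in R$. If $\beta$ is non-zero on $\fa$, then
$\pm\beta\in R$, so $\fm$ contains the coroot $H_\beta$. If $\beta$ vanishes on
$\fa$, then $\theta H_\beta=H_\beta$. In both cases
$H_\beta-\theta H_\beta\in\fm$, and these elements span $\fa$. Therefore
$\fp\subset\fm$, and $\fm=\fs$.
\end{proof}

\begin{lemma}
Let $\fs$ be a simple Lie algebra that is not of the form $\fsl_1(D)$ with $D$
of odd degree. Then $\fs$ has an automorphism of order two.
\label{lem:involution}
\end{lemma}

\begin{proof}
We have that $\fs$ is the Lie algebra of an absolutely simple adjoint group
$\mathbf G$ over a finite extension $E/\Q_p$, and $\mathbf G(E)$ acts faithfully
on $\fs$. If $\mathbf G$ is isotropic, it contains a split torus of rank one,
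and hence an element of order two.

Otherwise, $\mathbf G=\PGL_1(D)$ for a central division algebra $D$ over $E$, by
Kneser's classification of anisotropic groups over $p$-adic fields
\cite[Theorem 6.5]{PlatonovRapinchuk}. The degree of $D$ is even by hypothesis,
so $D$ contains the unramified quadratic extension $E(\sqrt d)$ of $E$. The
class of $\sqrt d$ has order two in $D^\times/E^\times$.
\end{proof}

\section{Nilpotent Lie algebras}
\label{sec:nilpotent}

\begin{theorem}
Let $\fg$ be nilpotent. Assume either that the finite subgroups of $\Aut(\fg)$
are abelian, or that Assumption \ref{ass:leo} holds for every $K$. Then $\fg$
is Galois if and only if there are $K$, $\Delta$ and $c$ as in Notation
\ref{not:K}, and an action of $\Delta$ on $\fg$, such that $\fg^\ab$ is a
quotient of $\Q_p\oplus\Q_p[\Delta](1-c)$.
\label{th:nilpotent}
\end{theorem}

\begin{proof}
Suppose that $\fg$ is Galois, and let $K$ and $\Delta$ be given by Proposition
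\ref{prop:obstruction}. By Lemma \ref{lem:lift}, $\Delta$ lifts to a subgroup of
$\Aut(\fg)$. Either hypothesis implies Assumption \ref{ass:leo} for $K$, the
first one by Theorem \ref{th:brumer}. The condition then follows from Lemma
\ref{lem:cohomology}.

Conversely, the condition is preserved when $\Delta$ is replaced by its image in
$\Aut(\fg)$ and $K$ by the corresponding subfield. After this replacement,
Assumption \ref{ass:leo} holds again. We conclude by Lemma \ref{lem:frattini}
and Theorem \ref{th:criterion}.
\end{proof}

For two generators, no hypothesis is needed and number fields disappear from
the statement.

\begin{theorem}
A nilpotent Lie algebra $\fg$ with $\dim\fg^\ab=2$ is Galois if and only if it
has an automorphism of finite even order that does not act on $\fg^\ab$ as a
scalar.
\label{th:twogen}
\end{theorem}

\begin{proof}
Write $V=\fg^\ab$. Let $\sigma$ be such an automorphism, of order $2m$, and let
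$c=\sigma^m$. By Lemma \ref{lem:lift}, $c$ acts non-trivially on $V$. If its
eigenvalues are $1$ and $-1$, take $\Delta=\langle c\rangle$, so that
$V\cong\Q_p\oplus\Q_p[\Delta](1-c)$. If $c$ acts as $-1$, take
$\Delta=\langle\sigma\rangle$. A non-scalar endomorphism of a plane has a cyclic
vector, so $V$ is a quotient of $\Q_p[\Delta](1-c)$. In both cases, $\fg$ is
Galois by Lemma \ref{lem:frattini} and Corollary \ref{cor:abelian}.

Conversely, suppose that $\fg$ is Galois, and let $K$ and $\Delta\subset\GL(V)$
be given by Proposition \ref{prop:obstruction}. We claim that $\Delta$ has even
order and does not consist of scalars. The second assertion holds because $V$ is
a cyclic $\Q_p[\Delta]$-module, by \eqref{eq:cft}.

Assume that $\Delta$ has odd order. The degree of an absolutely irreducible
representation divides the order of the group, so $V\otimes\overline\Q_p$ is a
sum of two characters. Hence $\Delta$ is abelian, and $K$ is a real abelian
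field. By Theorem \ref{th:brumer} and Lemma \ref{lem:cohomology}, $A_K$ has
dimension one and cannot surject onto $V$. This proves the claim.

If $\Delta$ contains a non-scalar involution, it has a non-scalar element of
even order. Otherwise $-1\in\Delta$. In that case, for any non-scalar
$\tau\in\Delta$, one of $\tau$ and $-\tau$ has even order. Lemma \ref{lem:lift}
lifts this element to an automorphism of $\fg$ of the same order.
\end{proof}

\begin{remark}
Removing $K$ from Theorem \ref{th:nilpotent} would solve the classical inverse
Galois problem. By a theorem of Bryant and Groves \cite{BryantGroves}, if
$\dim V\geq2$, every algebraic subgroup of $\GL(V)$ is the group induced by
$\Aut(\fg)$ for some nilpotent Lie algebra $\fg$ with $\fg^\ab=V$.

Let $H$ be a finite group of order at least three, and apply this to
$H\times\{\pm1\}$ acting on $V=\Q_p[H]$. By Lemmas \ref{lem:lift} and
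\ref{lem:frattini}, the resulting Lie algebra satisfies Assumption
\ref{ass:gen} with $c=-1$. If it is Galois, Proposition \ref{prop:obstruction}
gives a field $K$, with group $\Delta\subset H\times\{\pm1\}$, such that
\[\#H\leq\dim A_K\leq\#\Delta.\]
As $[K:\Q]\geq3$, the field $K$ has a unit of infinite order, so the second
inequality is strict by \eqref{eq:cft}. Thus $\Delta=H\times\{\pm1\}$, and $H$
is a Galois group over $\Q$.
\label{rem:igp}
\end{remark}

\section{Applications}
\label{sec:applications}

\subsection{Lie algebras of small dimension}

\begin{proposition}
Every Lie algebra with an abelian ideal of codimension one is Galois.
\label{prop:almost_abelian}
\end{proposition}

\begin{proof}
Write $\fg=\Q_ph\oplus V$, where $V$ is an abelian ideal. Decompose
$V=V_1\oplus\cdots\oplus V_r$ into cyclic $\Q_p[\ad h]$-modules, with generators
$v_1,\ldots,v_r$. Let $\Delta=\{\pm1\}^r$ fix $h$ and act on $V_i$ through its
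$i$-th coordinate. This is an action by Lie automorphisms. Assumption
\ref{ass:gen} holds with
\[c=(-1,\ldots,-1),\qquad x=h,\qquad y=v_1+\cdots+v_r,\]
because the span of $\Delta y$ contains every $v_i$. Now apply Corollary
\ref{cor:abelian}.
\end{proof}

\begin{theorem}
Every Lie algebra $\fg$ of dimension at most four is Galois.
\label{th:four}
\end{theorem}

\begin{proof}
We may assume that $\fg\neq0$. In each case, we either use Proposition
\ref{prop:almost_abelian} or verify the hypothesis of Corollary
\ref{cor:abelian}.

\emph{Case 1: $\fg$ is not solvable.} By Levi's theorem, $\fg$ is the product of
a three-dimensional simple Lie algebra $\fs$ and its centre $\Q_pz$, where
possibly $z=0$. The Lie algebra $\fs$ consists of the trace zero elements of a
quaternion algebra over $\Q_p$, which may be split. Let $i,j,ij$ be a standard
basis of $\fs$. Let $c$ act on $\fs$ as conjugation by $i$ and fix $z$, and put
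\[\Delta=\langle c\rangle,\qquad x=i+z,\qquad y=j.\]
Then $[x,y]=2ij$, and $[y,ij]$ is a non-zero multiple of $i$. Hence $x$ and $y$
generate $\fg$.

\emph{Case 2: $\fg$ is nilpotent.} Then $\fg$ is abelian, the Heisenberg algebra
of dimension three, the product of the latter with $\Q_p$, or the algebra with
non-zero brackets $[e_1,e_2]=e_3$ and $[e_1,e_3]=e_4$ (see \cite{deGraaf}). Each
of them has an abelian ideal of codimension one.

In the remaining cases, $\fg$ is solvable and its nilradical $\fn$ is a proper
ideal. Recall that $\fn$ contains $[\fg,\fg]$ and consists of the
$\ad$-nilpotent elements of $\fg$. An element that acts nilpotently on $\fn^\ab$
also acts nilpotently on $\fn$, and hence on $\fg$. Therefore $\fg/\fn$ embeds
in $\End(\fn^\ab)$ as a commutative subspace without non-zero nilpotent
elements.

\emph{Case 3: $\dim\fg/\fn=1$.} If $\fn$ is abelian, Proposition
\ref{prop:almost_abelian} applies. Otherwise, $\fn=V\oplus\Q_pz$ is the
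Heisenberg algebra, where $V$ is a plane and $z$ spans the centre. Write
$\fg=\Q_ph\oplus\fn$. Every linear map $V\to\Q_pz$ is induced by an inner
derivation of $\fn$. After adding an element of $V$ to $h$, we may thus assume
that $[h,V]\subset V$.

Define $\Delta$, $c$, $x$ and $y$ from a decomposition of $V$ into cyclic
$\Q_p[\ad h]$-modules, as in Proposition \ref{prop:almost_abelian}, and let
$\Delta$ act on $z$ by the determinant of its action on $V$. This is an action
by Lie automorphisms. The subalgebra generated by $x$ and $\Delta y$ contains
$h$ and $V$, so it is $\fg$.

\emph{Case 4: $\dim\fg/\fn\geq2$.} Then $\dim\fn\leq2$ and
$\dim\End(\fn^\ab)\geq2$. Hence $\fn$ is abelian of dimension two, and the image
$A$ of $\fg/\fn$ in $\End(\fn)$ has dimension two. The centraliser of a
non-scalar element of $A$ also has dimension two, so it is equal to $A$. Thus
$A$ is a reduced quadratic $\Q_p$-algebra, and $\fn$ is free of rank one over
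it.

Let $h\in\fg$ act on $\fn$ as the identity. Then $\ker(\ad h)$ is a subalgebra
complementary to $\fn$. It follows that $\fg\cong A\times A$, with bracket
\[[(a,b),(a',b')]=(0,ab'-a'b).\]
Write $A=\Q_p[\delta]$ with $\delta^2=d\in\Q_p^\times$. Let $c$ act on both
coordinates by $\delta\mapsto-\delta$, and put
\[\Delta=\langle c\rangle,\qquad x=(1,0),\qquad y=(\delta,\delta).\]
The subalgebra generated by $x$ and $y$ contains $[x,y]=(0,\delta)$, hence
$(\delta,0)$, and hence their bracket $(0,d)$. It is therefore $\fg$.
\end{proof}

\begin{theorem}
Let $\fg$ have basis $h_1,h_2,e_1,e_2,e_3$, the only non-zero brackets of basis
elements being, up to antisymmetry,
\[[h_1,e_1]=e_1,\qquad[h_2,e_2]=e_2,\qquad[h_1,e_3]=2e_3,\qquad
[h_2,e_3]=3e_3.\]
Then $\fg$ is not Galois.
\label{th:five}
\end{theorem}

\begin{proof}
The plane $\fg^\ab$ acts on $[\fg,\fg]=\langle e_1,e_2,e_3\rangle$ with three
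distinct weights $\lambda_1,\lambda_2,\lambda_3$. They span the dual of
$\fg^\ab$ and, up to a scalar, their only linear relation is
\[2\lambda_1+3\lambda_2-\lambda_3=0.\]
An automorphism of $\fg$ permutes the weights, and this permutation multiplies
the vector $(2,3,-1)$ by a scalar. The scalar is a rational root of unity, so it
is $\pm1$. The three coordinates have distinct archimedean absolute values, so
the permutation is trivial. Thus $\Aut(\fg)$ acts trivially on $\fg^\ab$, and
Corollary \ref{cor:fixed} applies.
\end{proof}

\subsection{Triangular matrices}

\begin{corollary}
Let $n\geq2$. The Lie algebra $\fn_n$ of strictly upper triangular $n\times n$
matrices is Galois. The Lie algebra $\fb_n$ of upper triangular matrices of
trace zero is Galois if and only if $n\leq3$.
\end{corollary}

\begin{proof}
Conjugation by diagonal matrices gives an action of $\Delta=\{\pm1\}^{n-1}$ on
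$\fn_n$ that changes the signs of the simple root vectors independently. With
$c=(-1,\ldots,-1)$, the module $\fn_n^\ab$ is a quotient of
$\Q_p[\Delta](1-c)$. The first claim follows from Lemma \ref{lem:frattini} and
Corollary \ref{cor:abelian}.

Theorem \ref{th:four} covers $\fb_2$. The quotient of $\fb_3$ by
$[\fn_3,\fn_3]$ is the Lie algebra of Case 4 above, with $A=\Q_p\times\Q_p$, and
the involution used there lifts to the diagram automorphism of $\fb_3$. Lift
the generators $x$ and $y$ to eigenvectors. The subalgebra that they generate
contains a subspace of $\fn_3$ surjecting onto $\fn_3^\ab$. Hence it contains
$\fn_3$ and is equal to $\fb_3$.

For any $n$, an automorphism of $\fb_n$ permutes the simple roots, which are the
weights of $\fb_n^\ab$ on $\fn_n^\ab$. It also permutes the sums of two adjacent
simple roots, which are the weights on the next quotient of the lower central
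series of $\fn_n$. So it acts on $\fb_n^\ab$ through a diagram automorphism. The
subspace fixed by all diagram automorphisms has dimension $\lfloor n/2\rfloor$,
and Corollary \ref{cor:fixed} excludes $n\geq4$.
\end{proof}

\subsection{Anisotropic Lie algebras}

\begin{theorem}
Let $\fg$ be a reductive Lie algebra in which no simple factor $\fsl_1(D)$, with
$D$ of odd degree, occurs with multiplicity exactly one. Then $\fg$ is Galois.
\label{th:reductive}
\end{theorem}

\begin{proof}
Every integer greater than one is a sum of twos and threes. We can thus group
the factors $\fsl_1(D)$ of odd degree into pairs and triples of isomorphic
factors. Each pair has the involution that exchanges its two members, and each
of the other simple factors has an involution by Lemma \ref{lem:involution}.
Hence
\[\fg=\fs\times\fu^3\times\Q_p^m,\]
where $\fs$ and $\fu$ are semisimple, possibly zero, and $\fs$ has an involution
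$\theta$ that fixes no non-zero ideal pointwise.

Choose distinct primes $\ell_1,\ldots,\ell_m>3$, and let
\[K=\Q\bigl(\mu_3,\sqrt[3]2,\sqrt{-\ell_1},\ldots,\sqrt{-\ell_m}\bigr).\]
This field is abelian over $\Q(\mu_3)$, so it satisfies Assumption
\ref{ass:leo} by Theorem \ref{th:brumer}. We can identify
\[\Delta=S_3\times\{\pm1\}^m,\qquad c=\bigl((12),-1,\ldots,-1\bigr).\]
Let the odd permutations act on $\fs$ as $\theta$ and the even ones trivially.
Let $S_3$ permute the three copies of $\fu$, and let $\{\pm1\}^m$ act
coordinatewise on $\Q_p^m$.

Apply Lemma \ref{lem:generation} to the action of $c$ on $\fs\times\fu^2$. We
obtain generators of the form $(x',x_0,x_0)$ and $(y',y_0,-y_0)$, with
$\theta x'=x'$ and $\theta y'=-y'$. Put
\[x=(x';\,x_0,x_0,x_0;\,0,\ldots,0),\qquad
y=(y';\,y_0,-y_0,0;\,1,\ldots,1).\]
Then $x\in\fg^\Delta$ and $cy=-y$. Let $\fm$ be the subalgebra generated by $x$
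and $\Delta y$.

Since $\fm$ is $\Delta$-stable, it surjects onto the product of $\fs$ with any
two of the three copies of $\fu$. In particular, it surjects onto every simple
factor of $\fg$ and onto the product of any two of them. A subalgebra of a
product of simple Lie algebras with this property is the whole product (this is
Ribet's lemma, see \cite{Ribet}). Hence $\fm$ surjects onto $\fs\times\fu^3$,
and $[\fm,\fm]=\fs\times\fu^3$. The span of $\Delta y$ surjects onto $\Q_p^m$,
so $\fm=\fg$. Thus Assumption \ref{ass:gen} holds, and Theorem
\ref{th:criterion} completes the proof.
\end{proof}

\begin{remark}
Suppose that a simple factor $\fs$ of a reductive Lie algebra $\fg$ has
multiplicity one and has no automorphism of order two. If $L/\Q$ realises
$\fg$, then $\Gal(L/\Q)$ preserves $\fs$, and complex conjugation acts trivially
on it. So $L$ contains a totally real Galois extension of $\Q$ with Lie algebra
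$\fs$. Theorem \ref{th:criterion} cannot produce such an extension, because
Assumption \ref{ass:gen} forces $y=0$ when $c$ acts trivially. This case remains
open.
\label{rem:odd}
\end{remark}

\end{document}
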